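\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vp}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Unconditional bases in all subspaces]{A non-Hilbertian Banach space all of whose subspaces have an unconditional basis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Banach spaces; Unconditional bases; Frames; Associated spaces}
\subjclass[2020]{Primary 46B15, Secondary 46B03, 46B45, 46C15}

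\begin{document}

\begin{abstract}
We prove that there is a Banach space with a symmetric basis which is not isomorphic to a Hilbert space, and all of whose subspaces have an unconditional basis. To obtain this result, we construct a Schauder frame for each subspace and prove matching upper and lower estimates for the size of an associated space. These estimates allow the subspace to absorb the redundancy of the frame.
\end{abstract}
\maketitle

\section{Introduction}

A subspace of a Hilbert space inherits a coordinate system from the whole space. The orthogonal projection of an orthonormal basis is a Parseval frame, and every Parseval frame arises in this way \cite{HL}. The redundancy of such a frame is never necessary, since the subspace has an orthonormal basis of its own. For Banach spaces the corresponding notions are as follows \cite{CDOSZ}.

\begin{defn}
A sequence $(x_i,f_i)\subset E\times E^*$ is a \emph{Schauder frame} for $E$ if $x=\sum f_i(x)x_i$ for all $x\in E$. A space $Z$ with a basis $(z_i)$ is an \emph{associated space} if the analysis map $x\mapsto\sum f_i(x)z_i$ and the reconstruction map $z_i\mapsto x_i$ are bounded.
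\end{defn}

An associated space is the direct sum of a copy of $E$ and the kernel of the reconstruction map. Beanland, Freeman and Liu \cite{BFL} used upper and lower estimates to construct associated spaces which retain the properties of a given frame, such as being shrinking. Theorems of this kind start from a frame and end with a basis of a larger space. For a general subspace there is an obstacle at both ends. It may have no frame \cite{En}, and it may have a frame but no basis \cite{Sz}.

It is a long-standing question whether Hilbert space is the only Banach space in which every subspace has an unconditional basis. Such a space must have type $2-\vp$ and cotype $2+\vp$ for all $\vp>0$ \cite{Sa}. The strongest evidence for a positive answer is the following theorem of Komorowski and Tomczak-Jaegermann.

\begin{thm}[\cite{KT1,KT2}]
If every subspace of an infinite dimensional Banach space $X$ has an unconditional basis, then $X$ contains $\ell_2$. If every subspace of $\ell_2(X)$ has an unconditional basis, then $X$ is isomorphic to $\ell_2$.
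\end{thm}

The first assertion, together with Gowers' dichotomy, solved the homogeneous space problem \cite{G}. In the other direction, Johnson \cite{J} found a non-Hilbertian space all of whose subspaces have a basis. Johnson and Szankowski \cite{JS} found a non-Hilbertian space with a symmetric basis all of whose subspaces have the approximation property. Our main theorem answers the question negatively. All spaces are real and all subspaces are closed.

\begin{thm}\label{T:main}
There is a reflexive Banach space $X$ with a symmetric basis such that $X$ is not isomorphic to $\ell_2$ and every subspace of $X$ has an unconditional basis.
\end{thm}

As in \cite{JS}, the space departs from Hilbert space very slowly. Let $\La=100$, let $0=N_{-1}<N_0<N_1<\cdots$, and put $w_j=\La^k$ for $N_{k-1}<j\le N_k$. Then $X$ is the Lorentz space of sequences with $\sum w_j(x_j^*)^2<\infty$, where $(x_j^*)$ is the decreasing rearrangement of $(|x_j|)$. For a sequence $n=(n_k)_{k\ge0}$ of nonnegative integers we define in Section \ref{S:2} a space $X(n)$ with an unconditional basis. Up to equivalence, it is the $\ell_2$-sum of the spaces $\R^{n_k}$ with $\|x\|^2=\sum_j\max(\La^k,w_j)(x_j^*)^2$. Theorem \ref{T:main} follows from a description of all subspaces.

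\begin{thm}\label{T:class}
If $(N_k)$ increases fast enough, then every infinite dimensional subspace of $X$ is isomorphic to $X$ or to one of the spaces $X(n)$.
\end{thm}

In Section \ref{S:3} we construct for a subspace $E$ an associated space in which the kernel of the reconstruction map has an unconditional basis. This space is much too large, and Section \ref{S:4} gives a sampling theorem with which to reduce it. In Section \ref{S:5} we prove an upper estimate, $E\oplus X(g)\cong X(h)$ with control of $g$ and $h$, and a lower estimate, which gives a complemented subspace $X(n)$ of $E$ of comparable size. After splitting off finitely many such subspaces, there is enough room to absorb $X(g)$.

Several ingredients come from elsewhere. The recursion in Section \ref{S:3} is modelled on the Riccati equation of linear control, and the associated space is built from the usual unitary dilation of a contraction. We use the selection theorems of \cite{MSS,KLS,SS}, following the use of such theorems for restricted invertibility in \cite{BT} and for sampling frames in \cite{NOU,FS}. The regroupings of direct sums are forms of Pe\l czy\'nski's decomposition method \cite{P}.

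\section{Graded spaces}\label{S:2}

We write $|\cdot|$ for the norm of $\ell_2$ and for the operator norm on $\ell_2$, and $|\cdot|_{\HS}$ for the Hilbert--Schmidt norm. The symbol $\lesssim$ denotes inequality up to an absolute constant. Parameters are chosen in the order $\vp_0,N_0,\vp_1,N_1,\dots$, with
\[
N_k\ge \vp_k^{-1},\qquad \vp_{k+1}=(\La^{k+1}N_kD_k)^{-10}.
\]
Here $D_k=D(N_k,\vp_k)$ is given by Lemma \ref{L:step}, which is independent of this section. No implied constant depends on these choices, so we may take $\vp_0$ small compared with all absolute constants below.

A matrix is \emph{$N$-sparse} if each row and column has at most $N$ nonzero entries. Vectors are regarded as matrices with one column. A function $F$ is a \emph{modulus} for $T$ if $|T|\le F(1)$ and, for each $j$, $T$ is within $1/j$ of an $F(j)$-sparse matrix. Given moduli for some matrices, we obtain moduli for their sums, products and adjoints. By polynomial approximation, the same is true for a fixed continuous function of a self-adjoint matrix.

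We call a matrix constructed below \emph{$k$-local} if it has a modulus depending only on $k$ and $\vp_0,N_0,\dots,N_k$. In particular, the modulus must not depend on the subspace, the vectors or the dimensions involved. There are finitely many constructions in the paper, so one modulus serves for each $k$. We choose $N_{k+1}$ after it is known, in such a way that
\begin{equation}\label{E:local}
\text{every $k$-local matrix is within $\vp_j$ of an $N_j$-sparse matrix for all $j>k$.}
\end{equation}
We also let $N_{k+1}$ exceed finitely many other quantities which depend only on the earlier parameters. This is the meaning of ``fast enough'' in Theorem \ref{T:class}.

\begin{defn}
Let $I$ be a countable set in which each $i$ has a \emph{level} $l(i)\in\{0,1,\dots\}$. The \emph{graded space} on $I$ has the norm
\[
\|x\|^2=\sum_i\La^{l(i)}x_i^2+\sum_jw_j\Big(\frac1j\sum_{i\le j}x_i^*\Big)^2 .
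\]
We denote it by $X(n)$, where the \emph{profile} $n=(n_k)$ counts the coordinates of each level. We write $P_k$ and $Q_k$ for the projections onto level $k$ and onto the levels at most $k$.
\end{defn}

The unit vectors form a $1$-unconditional basis, and $X=X(\infty,0,0,\dots)$. A bounded change of the levels gives an equivalent norm. Let $\Sigma_k$ be the set of $N_k$-sparse vectors supported on levels at most $k$, and let $\sigma_k(x)$ be the $\ell_2$-distance from $x$ to $\Sigma_k$. We have $\frac1j\sum_{i\le j}x_i^*=\int_0^1x^*_{\lceil uj\rceil}du$ and $\sum w_j(x^*_{\lceil uj\rceil})^2\lesssim u^{-3/2}\sum w_j(x_j^*)^2$. Thus the averages in the norm may be replaced by $x_j^*$, and
\[
\|x\|^2\approx|x|^2+\sum_k\La^k\sigma_k(x)^2 .
\]
Taking differences of best approximations, we can write $x=\sum x^{(k)}$ with $x^{(k)}\in\Sigma_k$ and $\sum\La^k|x^{(k)}|^2\lesssim\|x\|^2$. We call this a \emph{standard decomposition}. We often use Hardy's inequality $\sum_j\La^j(\sum_{k\ge j}t_k)^2\lesssim\sum_k\La^kt_k^2$.

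Suppose that the vectors $u_i$ are disjointly supported and that $\lambda(i)\ge0$ are integers with $\#\{i:\lambda(i)\le j\}\le N_j^3$ for all $j$. Then
\begin{equation}\label{E:disjoint}
\sum\|u_i\|^2\lesssim\Big\|\sum u_i\Big\|^2\lesssim\sum\big(\|u_i\|^2+\La^{\lambda(i)}|u_i|^2\big).
\end{equation}
Indeed, $\sum\sigma_j(u_i)^2\le\sigma_j(\sum u_i)^2$ and $\sigma_{j+1}(\sum u_i)^2\le\sum_{\lambda(i)\le j}\sigma_j(u_i)^2+\sum_{\lambda(i)>j}|u_i|^2$. By \eqref{E:disjoint}, no block sequence is equivalent to the basis of $c_0$ or $\ell_1$, so graded spaces are reflexive. It also shows that a graded space is the $\ell_2$-sum of its levels. If the levels are finite, it follows that every infinite dimensional subspace contains a complemented copy of $\ell_2$.

An operator between subspaces of graded spaces is \emph{regular} if it is bounded for both $\|\cdot\|$ and $|\cdot|$, and $\|T\|$ denotes the larger of its two norms. We write $\simeq$ for regular isomorphism and $\cong$ for isomorphism. A matrix $T$ is \emph{triangular} if each $TQ_k$ is $(k+3)$-local and has range in the levels at most $k+3$.

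\begin{lem}\label{L:est}
\begin{enumerate}
\item[(a)] If $x=\sum_{k\ge k_0}u_k$, where $u_k=Q_ku_k$ is $k$-local, then $\|x\|^2\lesssim\sum\La^k|u_k|^2+\vp_{k_0+1}$.
\item[(b)] If each $Q_kTQ_k$ is $(k+3)$-local, then $\|Tx\|^2\lesssim(|T|^2+\vp_0)\|x\|^2+\sum\La^k|P_kTx|^2$. In particular, $\|T\|^2\lesssim|T|^2+\vp_0$ if $T$ is triangular.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), \eqref{E:local} gives $\sigma_j(x)\le\sum_{k\ge j}|u_k|+\vp_j$, and the last term is absent for $j\le k_0$. In (b), it gives $\sigma_{k+4}(Tx)\le|(1-Q_k)Tx|+|T|\sigma_k(x)+\vp_{k+4}|x|$. Now apply Hardy's inequality. For triangular $T$ we have $|P_kTx|\le|T|\,|(1-Q_{k-4})x|$.
\end{proof}

The next definition compares profiles, which may now be arbitrary sequences in $[0,\infty)$. It allows coordinates to be moved to higher levels at an exponential price.

\begin{defn}
We write $g\preceq n$ if there are $C\in\N$ and numbers $g_{lk}\ge0$, vanishing for $k<l-C$, such that for all $k$ and $l$,
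\[
g_k\le N_{k+C}+\sum_lg_{lk},\qquad\sum_kg_{lk}\le n_l,\qquad\sum_k\La^{k-l}g_{lk}\le Cn_l .
\]
\end{defn}

This relation respects sums and positive multiples. It is transitive, as one sees by composing two arrays proportionally. It is important that the middle inequality has no constant. We call $g$ \emph{negligible} if $g_k\le N_{k+C}$ for some $C$. In that case $Q_kx\in\Sigma_{k+C+1}$ for all $x\in X(g)$, so $X(g)$ is isomorphic to a Hilbert space.

\begin{prop}\label{P:trace}
Let $g$ and $n$ be profiles with finite integer values. If the identity of $X(g)$ factors regularly through $X(n)$, then $g\preceq7n$.
\end{prop}

\begin{proof}
Let $ST=1$ be the factorization. Testing on unit vectors, we find $K\ge|S|,|T|$ with
\[
\sum_l\La^{l-k}|P_lTP_k|_{\HS}^2\le K^2g_k,\qquad\sum_k\La^{k-l}|P_kSP_l|_{\HS}^2\le K^2n_l .
\]
Choose $r$ with $\La^r\ge100K^4$, and divide the levels into intervals $\Delta$ of length $r$. Let $\Delta'$ be the union of $\Delta$ and its neighbours, and let $P_<$ and $P_>$ project onto the levels below and above $\Delta'$. In the identity $P_\Delta=P_\Delta S(P_<+P_{\Delta'}+P_>)TP_\Delta$, the middle term has rank at most $n(\Delta')=\sum_{l\in\Delta'}n_l$. The last term has squared Hilbert--Schmidt norm at most $g(\Delta)/100$. Hence
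\[
g(\Delta)\le2n(\Delta')+4K^2|P_\Delta SP_<|_{\HS}^2 .
\]
Let level $l$ send $2n_l$ to each $\Delta$ with $l\in\Delta'$, and $4K^2|P_\Delta SP_l|^2_{\HS}$ to each higher $\Delta$. Divide what $\Delta$ receives in proportion to the $g_k$. Level $l$ sends at most $(6+4K^4\La^{-r})n_l\le7n_l$, and the weighted sum is at most a constant times $n_l$.
\end{proof}

\begin{lem}\label{L:embed}
Let $r\ge0$, and for $j\ge l+r$ let $b_{lj}\in\{0,1,\dots,\infty\}$ satisfy $\sum_j\La^{j-l-r}b_{lj}\le n_l$. Put $b_j=\sum_lb_{lj}$. Then $X(b)$ is isomorphic to a complemented subspace of $X(n)\oplus\ell_2$. The summand $\ell_2$ may be omitted if all $b_{lj}\in\{0,\infty\}$.
\end{lem}

\begin{proof}
Fix $l$ and $j$, let $M=\La^{j-l-r}$, and let $s$ be the least power of two with $s\ge N_j$. Let $O_i$ act on $(\R^s)^{\otimes M}$ by a normalized Hadamard matrix on the $i$th factor. Then $Jx=M^{-1/2}(O_ix)_{i\le M}$ is a $j$-local isometry. The matrix $JJ^*$ has diagonal $1/M$, and its other entries have modulus at most $1/(Ms)$. Thus $|J^*z|^2\le2|z|^2/M$ for $N_j$-sparse $z$.

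Round $b_{lj}$ down to a multiple of $s^M$, which changes $b$ by a negligible profile. Use copies of $J$ to map these coordinates into level $l$ of $X(n)$, with disjoint sets of target coordinates. The resulting isometry $T$ is triangular. If $z_j\in\Sigma_j$ is the restriction of $x$ closest to $x$, then
\[
\sum_j\La^j|P_jT^*x|^2\lesssim\sum_j\La^j\big(\sigma_j(x)^2+|P_jT^*z_j|^2\big)\lesssim\La^r\|x\|^2 .
\]
By Lemma \ref{L:est}(b), $T^*$ is a bounded left inverse of $T$.
\end{proof}

The complement in Lemma \ref{L:embed} is not obviously a graded space. A shift of levels lets us find one which is.

\begin{prop}\label{P:absorb}
If $g$ and $n$ have finite integer values and $g\preceq n/2$, then $X(n)\oplus\ell_2\cong X(g)\oplus X(n')\oplus\ell_2$ for some profile $n'$ with finite values.
\end{prop}

\begin{proof}
After a negligible change of $g$, we may assume that the $g_{lk}$ are integers and $g_k=\sum_lg_{lk}$. Choose $r$ with $\La^r\ge4C$, and put $b_{lj}=\sum_{k\ge j}g_{lk}$. Let $G_0$ and $G_1$ be the parts of $X(g)$ coming from the terms with $k<l+r$ and $k\ge l+r$. Let $G_2$ have $b_{l,l+r}$ coordinates of level $l+r$ for each $l$. Let $B$ have $\sum_{l<j-r}b_{lj}$ coordinates of level $j$.

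Put $n'_l=n_l-\sum_kg_{lk}\ge n_l/2$. A bounded change of levels gives $X(n)\cong G_0\oplus G_2\oplus X(n')$. Since $b_{lj}=g_{lj}+b_{l,j+1}$, it also gives $G_2\oplus B\cong G_1\oplus B$. Finally, $\sum_{j>l+r}\La^{j-l-r}b_{lj}\le2C\La^{-r}n_l\le n_l'$. By Lemma \ref{L:embed}, $B$ is complemented in $X(n')\oplus\ell_2$, so we may replace $G_2$ by $G_1$.
\end{proof}

\section{Frames and associated spaces for subspaces}\label{S:3}

We shall describe a subspace by a sequence of local contractions. Define a continuous function $f:\R\to[0,1]$ by $f(u)=1$ for $u\ge1$, and
\[
f(u)=\Big(\frac{2-t}{2+t}\Big)_+\qquad\text{when }t=\La(1-u)\ge0 .
\]
Note that $f(u)\le2u^2$. For a positive contraction $y$, let $y^{(r)}$ be the $r^2$-sparse matrix with entries $\operatorname{sgn}(y_{ij})(|y_{ij}|-1/r)_+$.

\begin{lem}\label{L:step}
For all $N$ and $\vp>0$, there are $D=D(N,\vp)$ and a random variable $\mathbf r$ in $\{1,\dots,D\}$ with the following property. Let $0\le y\le1$, $\ba=f(y^{(\mathbf r)})$ and $\bb=1-\ba$. Let $\phi(u)$ be one of $u$, $\sqrt u$, $\sqrt u(1-u)$. Then for all $N$-sparse $w,z$ with $|w|,|z|\le1$,
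\begin{align}
\La\,\E\ip{(1-y)\phi(\ba)w}{\phi(\ba)w}&\le\E\ip{2\bb(1+\ba)^{-1}\phi(\ba)^2w}{w}+\vp,\label{E:R1}\\
\E\big(\ip{\bb w}{w}+\tfrac14|\bb w|^2\big)&\le4|z-w|^2+\La\ip{(1-y)z}{z}+\vp.\label{E:R2}
\end{align}
\end{lem}

\begin{proof}
Let $\theta_r(y,w,z)\ge0$ be the largest amount by which one of these inequalities fails when $\mathbf r=r$ and $\vp=0$. Let $\mathcal K$ be the pointwise closure of the set of all sequences $(\theta_r(y,w,z))_r$. It is compact and metrizable. We claim that $\mathcal K\subset c_0$. The coordinate functions are then weakly null in $C(\mathcal K)$, and Mazur's theorem gives the distribution of $\mathbf r$.

Take a sequence of triples $(y_n,w_n,z_n)$ and form the Hilbert space ultraproduct. Let $\mathcal H_0$ be the closed span of the classes of sequences of unit coordinate vectors. These classes form an orthonormal basis of $\mathcal H_0$, and $(w_n),(z_n)\in\mathcal H_0$. Let $Y$ be the compression of $(y_n)$ to $\mathcal H_0$. The operator $(y_n^{(r)})$ leaves $\mathcal H_0$ invariant and acts there as $Y^{(r)}$. Since $Y^{(r)}e\to Ye$ for each basis vector $e$, we have $\psi(Y^{(r)})\to\psi(Y)$ strongly for every bounded continuous $\psi$ \cite[Theorems VIII.20 and VIII.25]{RS}.

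It remains to check the inequalities with $\vp=0$ for $a=f(Y)$ and $b=1-a$. Put $t=\La(1-Y)$. On the range of $a$ we have $t=2b/(1+a)$, which gives \eqref{E:R1}. Also $b\le2t/(2+t)$, so $b+b^2/4\le4t/(4+t)$. This gives \eqref{E:R2}, as $\inf_z(4|z-w|^2+\ip{tz}{z})=\ip{4t(4+t)^{-1}w}{w}$.
\end{proof}

Fix a subspace $E$ of a graded space on a set $I$ whose levels are finite. Choose increasing finite dimensional subspaces $E_p$ with dense union in $E$. By repeating terms, starting from $\{0\}$, we may assume that $\sum_{j\ge p}\La^j\sigma_j(x)^2\le|x|^2$ on $E_p$.

Let $a^p_p$ be the orthogonal projection onto $E_p$. For $k=p-1,\dots,1$, let $\ba_k^p$ be given by Lemma \ref{L:step} with $N=N_k$, $\vp=\vp_k$ and $y=Q_ka^p_{k+1}Q_k$, and put $a_k^p=\E\ba_k^p$. Each step is continuous and $Q_k$ has finite rank. Passing to a limit along a subsequence of $p$, we obtain $k$-local matrices $\ba_k$ and $a_k=\E\ba_k$ satisfying the same recursion for all $k\ge1$. Put $\ba_0=a_0=0$ and
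\[
\bb_k=1-\ba_k,\qquad b_k=1-a_k,\qquad d_k=(1-a_k^2)^{1/2},\qquad\xi_{k,j}=a_ja_{j-1}\cdots a_{k+1}\quad(j\ge k).
\]
Then $b_k^2\le\E\bb_k^2\le b_k\le d_k^2\le2b_k$. The matrix $\ba_k$ is supported on the finite set
\[
I_k=\{i:l(i)\le k,\ (a_{k+1})_{ii}>D_k^{-2}\},\qquad I_0=\emptyset,
\]
and $f(u)\le2u^2$ gives $(a_k)_{ii}\le2(a_{k+1})_{ii}$.

By \eqref{E:R1}, Jensen's inequality and \eqref{E:local}, for $(k-1)$-local $w$ with $|w|\lesssim1$,
\begin{equation}\label{E:Ric}
\E|\bb_kw|^2+\La\ip{b_{k+1}a_kw}{a_kw}\le\ip{b_kw}{w}+O(\vp_k).
\end{equation}
Iterating, we obtain for $k$-local $w$ with $|w|\le1$ and all $j\ge k$,
\begin{equation}\label{E:orbit}
\sum_{i=k}^{j-1}\La^{i-k}|b_{i+1}\xi_{k,i}w|^2+\La^{j-k}\ip{b_{j+1}\xi_{k,j}w}{\xi_{k,j}w}\le\ip{b_{k+1}w}{w}+O(\vp_{k+1}).
\end{equation}

\begin{lem}\label{L:E}
\begin{enumerate}
\item[(a)] If $w$ is $k$-local, then $(\xi_{k,j}w)_j$ converges in $\ell_2$ to an element of $E$.
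\item[(b)] If $x\in E$, then $\sum\La^k|b_kx|^2\lesssim\|x\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Convergence follows from \eqref{E:orbit}. Let $s_j=a_j^p\cdots a_{k+1}^pw$. The same estimate bounds $\sum_{k<j\le p}\La^j|s_j-s_{j-1}|^2$ independently of $p$. Here the term $j=p$ is included because $a_p^p$ is a projection. Thus the vectors $s_p\in E_p$ converge in $\ell_2$, along our subsequence, to $\lim_j\xi_{k,j}w$. For $k+1<j\le p$ we have $\sigma_j(s_p)\le|s_p-s_{j-1}|+\vp_j$. By Hardy's inequality and the choice of $E_p$, the norms $\|s_p\|$ are bounded. Reflexivity shows that the limit is in $E$.

(b) We may assume that $\|x\|=1$ and $x\in E_p$ for large $p$. Let $z_k\in\Sigma_k$ be best approximations of $x$. Apply \eqref{E:R2} to $w=z_{k-1}$ and $z=z_k$, multiply by $\La^k$ and sum. This gives
\[
\tfrac14\sum_{0<k<p}\La^k|(1-a_k^p)z_{k-1}|^2\le4\sum_k\La^k|z_k-z_{k-1}|^2+\La^p|z_{p-1}-x|^2+1\lesssim1 .
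\]
Now let $p\to\infty$ and use $|x-z_{k-1}|=\sigma_{k-1}(x)$.
\end{proof}

Let $Z$ be the graded space whose $k$th level is a copy of $I$, and let $\iota_k$ be the inclusion of $\ell_2(I)$ as this level. Let $G$ be the part of $Z$ of level at least $1$. Define $\Phi_{-1}=0$ and
\[
\Phi_k=a_k\Phi_{k-1}+d_k\iota_k^*\quad(k\ge0),\qquad V\iota_k=\iota_ka_k-\Phi_{k-1}^*d_k\quad(k\ge1).
\]
Since $a_k^2+d_k^2=1$ and $\Phi_0=\iota_0^*$, induction shows that $y\mapsto(\Phi_ky,Q_kV^*y)$ is unitary on the $\ell_2$-completion of $Q_kZ$. Thus $\Phi_k\Phi_k^*=1$, the map $V:G\to Z$ is a triangular isometry for $|\cdot|$, and $\Phi_kVQ_k=0$. By Lemma \ref{L:E}(a), the strong limit $\Phi=\lim\Phi_k$ exists and sends unit coordinate vectors into $E$. We have $\Phi V=0$ and $\Phi^*\Phi+VV^*=1$.

\begin{thm}\label{T:frame}
\begin{enumerate}
\item[(a)] For $y\in Z$, $\sum\La^k\E|\bb_k\Phi_{k-1}y|^2\lesssim\|y\|^2$.
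\item[(b)] If $R:G\to Z$ is triangular, $|R|\lesssim1$, and $|R\iota_kz|\lesssim|d_kz|$ for all $k$ and $z$, then $\|RV^*\|\lesssim1$.
\item[(c)] $V$ has a left inverse $V^-$ with $\|V^-\|\lesssim1$, and $\Phi$ is a regular isomorphism of $\ker V^-$ onto $E$.
\end{enumerate}
\end{thm}

In particular, $Z$ is an associated space for an unconditionally convergent Schauder frame of $E$. The reconstruction map is $\Phi$, and its kernel is $VG$.

\begin{proof}
Let $\|y\|=1$ and take a standard decomposition $y=\sum y^{(k)}$. The vectors $\zeta_k=\Phi_ky^{(k)}$ and $s_k=\Phi_k\sum_{j\le k}y^{(j)}$ are $k$-local, and $s_k=a_ks_{k-1}+\zeta_k$. Put $\beta_k=\La^k\ip{b_ks_{k-1}}{s_{k-1}}$ and $\gamma_k=\La^k\E|\bb_ks_{k-1}|^2\le\beta_k$. By convexity and \eqref{E:Ric},
\[
\gamma_k+\beta_{k+1}\le\beta_k+2\La^{k+1}|b_{k+1}s_k||\zeta_k|+O(\La^k\vp_k)
\le\beta_k+\tfrac12\gamma_{k+1}+2\La^{k+1}|\zeta_k|^2+O(\La^k\vp_k).
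\]
Summing gives $\sum\gamma_k\lesssim1$, and (a) follows by Hardy's inequality.

For (b), apply Lemma \ref{L:est}(a) to
\[
RV^*y=\sum_kRQ_kV^*y^{(k)}-\sum_kR\iota_kd_ks_{k-1},
\]
noting that $|R\iota_kd_ks_{k-1}|\lesssim|d_k^2s_{k-1}|\le2|b_ks_{k-1}|$.

For (c), let $\iota:G\to Z$ be the inclusion. Part (b) applies to $V-\iota$, so we may take $V^-=\iota^*(1-(V-\iota)V^*)$. Next, $\Phi y$ is the sum of the vectors $a_{k+1}s_k-a_ks_{k-1}=\zeta_k-b_{k+1}s_k$. By Lemma \ref{L:est}(a), $\Phi$ is regular, and hence maps $Z$ into $E$.

Given $x\in E$ with $\|x\|=1$, let $z_k\in\Sigma_k$ be best approximations and put $v=\sum\Phi_k^*(z_k-a_kz_{k-1})$. Lemmas \ref{L:E}(b) and \ref{L:est}(a) give $\|v\|\lesssim1$, and $\Phi v=x$ by telescoping. Thus $\Phi$ maps $\ker V^-=(1-VV^-)Z$ onto $E$. Finally, if $y\in\ker V^-$ then $y=(1-VV^-)\Phi^*\Phi y$, so $|y|\lesssim|\Phi y|$.
\end{proof}

We measure the size of $E$ by the profile $\nu$ given by $\nu_0=\nu_1=0$ and
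\begin{equation}\label{E:nu}
\nu_k=\sum_{i\in I_{k-1}}\ \sum_{\omega}\E|\sqrt{\ba_k}\,\omega e_i|^2,\qquad\text{where $\omega$ runs through }b_{k-2},\ b_{k-1},\ \bb_k,\ \La^{-k}.
\end{equation}
A profile $g$ is \emph{small} if $g\preceq C\nu$ for an absolute constant $C$. Sums and bounded shifts of small profiles are small. The term $\omega=\La^{-k}$ gives
\begin{equation}\label{E:card}
\#I_{k-1}\le\La^{2k}D_{k-1}^2\nu_k\le\vp_k^{-1/2}\nu_k .
\end{equation}
Consequently $(\vp_{k+1}\sum_{l\le k}\#I_l)_k$ is small.

\begin{lem}\label{L:small}
For $1\le k\le j$ let $u_{kj}=\xi_{k-1,j}d_{k-1}$. The profiles with the following $k$th terms are small:
\[
\sum_{j\ge k}\big(\La^{j-k}|b_{j+1}u_{kj}|_{\HS}^2+|d_{j+1}u_{kj}|_{\HS}^2\big),\qquad|a_k-a_{k+1}|_{\HS}^2,\qquad|a_kb_k|_{\HS}^2 .
\]
\end{lem}

\begin{proof}
If $i\notin I_{k-1}$, then $b_{k-1}e_i=d_{k-1}e_i=e_i$. Moreover,
\[
\sum_{i\notin I_{k-1}}(a_k)_{ii}\le2\sum_{i\in I_k\setminus I_{k-1}}(a_{k+1})_{ii}\le2\nu_{k+1}.
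\]
Hence $|a_kb_{k-1}|^2_{\HS}\le\nu_k+2\nu_{k+1}$. Let $P$ project onto $\R^{I_{k-1}}$. By \eqref{E:Ric}, \eqref{E:card} and the Cauchy--Schwarz inequality,
\[
\sum_{i\in I_{k-1}}\ip{b_{k+1}u_{kk}e_i}{u_{kk}e_i}\le2\,\E\tr(\ba_k\bb_kb_{k-1}P)+O(\vp_k\#I_{k-1})\lesssim\nu_k .
\]
The remaining $i$ contribute at most $2\nu_{k+1}$. Applying \eqref{E:orbit} to the columns of $u_{kk}$, which vanish outside $I_{k-1}\cup I_k$, shows that the first profile is small.

The identity $\Phi_{j-1}\Phi_{j-1}^*=1$ gives $|b_{j+1}a_j|_{\HS}^2=\sum_{k\le j}|b_{j+1}u_{kj}|_{\HS}^2$. Thus $(|b_{j+1}a_j|_{\HS}^2)_j$ is dominated by the first profile in the sense of $\preceq$, and is small. To finish, write $a_k-a_{k+1}=a_kb_{k+1}-b_ka_{k+1}$ and $a_kb_k=a_kb_{k+1}+a_k(a_{k+1}-a_k)$.
\end{proof}

\section{Sampling in graded spaces}\label{S:4}

We use the following selection theorems. The \emph{Bessel bound} of a family $(v_i)$ in a Hilbert space is the norm of $\sum v_i\otimes v_i$.

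\begin{thm}\label{T:select}
\begin{enumerate}
\item[(a)] \cite{MSS} Let $v_i$ be independent, finitely valued random vectors with $\E|v_i|^2\le\alpha$ and $\sum\E\,v_i\otimes v_i\le\beta$. Some outcome has Bessel bound at most $(\sqrt\alpha+\sqrt\beta)^2$.
\item[(b)] \cite{KLS} Let $t_i$ be independent, finitely valued real random variables and let $(v_i)$ be vectors. For some outcome,
\[
\Big|\sum(t_i-\E t_i)v_i\otimes v_i\Big|^2\le16\Big|\sum\operatorname{Var}(t_i)|v_i|^2v_i\otimes v_i\Big| .
\]
\item[(c)] \cite{SS} Let $W\subset\R^m$ be a subspace and $0<\eta<1$. There is a set $\sigma$ of at least $\dim W-\eta m-1$ coordinates with $|P_Wx|^2\ge\eta^3|x|^2/4$ on $\R^\sigma$. There is a set $J$ of at most $\dim W+\eta m+1$ coordinates with $|P_Jx|^2\ge\eta^3|x|^2/4$ on $W$.
\end{enumerate}
\end{thm}

We apply (a) and (b) to countable families by a diagonal argument. The first assertion in (c) is restricted invertibility for the orthogonal projection $P_W$. The second follows by applying the first to $W^\perp$ and taking the complement of $\sigma$.

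These theorems control Hilbertian norms only. To control the graded norm, we shall combine only coordinates which are far apart in a suitable graph.

\begin{prop}\label{P:sample}
Let $\delta>0$ be a small absolute constant. Let $Y,Y',W$ be graded spaces, where the levels $W_k$ of $W$ are finite. Let $A:W\to Y$ be regular and $M:Y'\to W$ be triangular, with $\|A\|,|M|\le1$. For $i\in W_k$ put
\[
\pi_i=|Ae_i|^2+\La^{-k}\|Ae_i\|^2+|M^*e_i|^2+\vp_{k+2}.
\]
Then $AM$ is within $O(\delta)$ of an operator which factors regularly through a graded space $X(n)$ with
\[
n_k\le C_\delta\sum_{i\in W_k}\pi_i+\vp_{k+2}\sum_{l\le k}\#W_l+N_{k+4}.
\]
\end{prop}

\begin{proof}
The operator will be $(AH^*)(HM)$. Some coordinates will be \emph{kept}, meaning that $H$ is the identity on them. They cause no error, so once counted they are ignored. The \emph{epoch} $m(i)$ of $i\in W_k$ is the least $m$ with $\sum_{l\le k}\#W_l\le N_m$. We keep all $i$ with $m(i)\le l(i)+4$. For the others, $1/\pi_i\le N_{l(i)+2}\le N_{m(i)-3}$.

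\smallskip\noindent\emph{Step 1: a Hilbertian norm.}
Let $\Omega_j$ be the set of coordinates of $Y$, of level at most $j$, at which some $Ae_i$ with $m(i)\le j$ has modulus greater than $\vp_j/N_j$. Then $\#\Omega_j\le N_{j+1}$, so
\[
|x|_*^2:=|x|^2+\sum_j\La^j|(1-P_{\Omega_j})x|^2\gtrsim\|x\|^2 .
\]
If $v$ is supported on epochs at most $j$, then $v\in\Sigma_j$ and $|(1-P_{\Omega_j})Av|\le\sigma_j(Av)+\vp_j|v|$. Splitting a general $v$ at epoch $j$ and summing over $j$ gives $|Av|_*^2\lesssim\sum\La^{m(i)}v_i^2$. Thus $\tilde Ae_i=\La^{-m(i)/2}Ae_i$ defines an operator of norm $O(1)$ from $\ell_2$ into the Hilbert space given by $|\cdot|_*$. The same inequality with $v=e_i$ gives $|\tilde Ae_i|_*^2\lesssim\pi_i$.

Define $\tilde M$ on square summable sequences $(\eta_j)$ of vectors by
\[
(\tilde M\eta)_i=\sum_{j\ge m(i)-2}\La^{(m(i)-j)/2}(M\eta_j)_i .
\]
Then $|\tilde M|\lesssim1$ and $|\tilde M^*e_i|^2\lesssim\pi_i$. Hence the vectors $\psi_i=Ae_i\oplus M^*e_i\oplus\tilde Ae_i\oplus\tilde M^*e_i$ have Bessel bound $O(1)$, and $|\psi_i|^2\lesssim\pi_i$.

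Put $\tau_m=N_{m-2}^{-4}$. For $i$ of epoch $m$, write $Ae_i=u_i+r_i$, where $u_i$ consists of the entries of modulus greater than $\tau_m$. Since $|r_i|\le\sigma_{m-2}(Ae_i)+\tau_mN_{m-2}^{1/2}$, we have
\begin{equation}\label{E:ri}
|r_i|_*^2\lesssim\La^m|r_i|^2+\sum_{j\ge m}\La^j|(1-P_{\Omega_j})Ae_i|^2\lesssim\La^{l(i)}\pi_i .
\end{equation}

\smallskip\noindent\emph{Step 2: cells.}
Call distinct $i$ and $i'$, with $m(i)\le m(i')=m$, \emph{adjacent} if the supports of $u_i$ and $u_{i'}$ meet, or if one of
\[
\ip{r_i}{r_{i'}}_*,\qquad\ip{M^*e_i}{M^*e_{i'}},\qquad\ip{\psi_i}{\psi_{i'}}
\]
has modulus greater than $\tau_m$. The $u_{i'}$ of epoch $m$ form a $\tau_m^{-2}$-sparse matrix. So they, and hence the $r_{i'}$, have a Bessel bound for $|\cdot|_*$ depending only on $m$ and $N_{m-2}$. It follows that each $i$ of epoch at most $m$ is adjacent to at most $\Delta_m$ coordinates of epoch $m$, where $\Delta_m$ depends only on $m$ and $N_{m-2}$. We keep the coordinates of epoch $m$ which are adjacent to one of epoch at most $m-2$. There are at most $N_{m-2}\Delta_m$ of them.

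Let $d=\lceil\delta^{-2}\rceil$, and let $q_i$ be the largest power of two not exceeding $\delta^2/\pi_i$. We keep $i$ if $q_i<d$; then $\pi_i\gtrsim\delta^4$. In each epoch $m$ we now form \emph{cells}, one at a time. A cell consists of $q$ unused coordinates of the same level, all with $q_i=q$. We require them to be at mutual distance greater than $N_{m-2}$ in the graph on this epoch which joins adjacent coordinates and joins members of the same earlier cell. When no more cells can be formed, we keep what remains. The number of coordinates kept for this reason, or for adjacency, is bounded in terms of $m$ and $N_{m-2}$. So it is at most $N_{m-1}/N_{m-2}\le\vp_{k+2}\sum_{l\le k}\#W_l$ for each level $k$ in the epoch.

The cells have the following property.
\begin{quote}
$(*)$ Given cells of epoch $m$ with at most $N_{m-2}$ members in all, we can designate one \emph{parent} in each cell so that all the other members, the \emph{children}, are pairwise nonadjacent.
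\end{quote}
To see this, divide the union of the cells into connected components for adjacency. Regard each coordinate as an edge joining its cell to its component. This bipartite multigraph is a forest. Indeed, the last cell formed on a cycle would have two members joined by a forbidden short path. Root each tree at a component, and let the parent of a cell be its edge towards the root. The children then lie in distinct components.

\smallskip\noindent\emph{Step 3: the choice of $H$.}
In a cell $\beta$ of size $q$, take the $q$ rows $h$ of a Hadamard matrix with entries $\pm1$. Put $v_h=q^{-1/2}(\sum h_i\psi_i\oplus e_\beta)$, where the $e_\beta$ are new orthonormal vectors. The $v_h$ have Bessel bound $O(1)$. Since members of a cell are nonadjacent, $|v_h|^2\lesssim1/q$. Apply Theorem \ref{T:select}(b) with variables $t_h\in\{0,q/d\}$ of mean one. The resulting error is $O(\delta)$.

Let $H$ have a row $h/\sqrt d$, at the level of its cell, for each $h$ with $t_h\ne0$. Put $S=H^*H-1$. Then
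\begin{equation}\label{E:hilb}
|ASM|,\ |\tilde AS\tilde M|\lesssim\delta,\qquad|AH^*|,\ |\tilde AH^*|,\ |HM|\lesssim1 .
\end{equation}
The coordinate $e_\beta$ shows that each cell contributes $d(1+O(\delta))$ rows. This gives the bound on $n_k$. It also shows that the entries of $S$ are $O(1)$ and that its diagonal entries are $O(\delta)$. The matrix $HM$ is triangular after a bounded change of levels, so it is regular.

\smallskip\noindent\emph{Step 4: the graded estimates.}
For each $j$, let $\mathcal K_j$ be a set of at most $N_j$ cells of level at most $j-3$ and epoch at least $j+3$. Their union has at most $2N_{m-3}^2$ members in epoch $m$, so we may choose parents by $(*)$. For a cell in the union, and for its members, let $\lambda$ be the first $j$ for which the cell is in $\mathcal K_j$.

The children in even epochs are pairwise nonadjacent, as are those in odd epochs. In each of these two families the $u_i$ are disjoint. The vectors $\pi_i^{-1/2}M^*e_i$ have Bessel bound $O(1)$, since their off-diagonal Gram entries have absolute sum $O(\sum_m N_{m-2}^3\tau_m)$. By \eqref{E:ri}, the same holds for $(\La^{l(i)}\pi_i)^{-1/2}r_i$ in $|\cdot|_*$. With \eqref{E:disjoint}, this gives
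\begin{gather}
\Big\|\sum\alpha_iAe_i\Big\|^2\lesssim\sum_{\text{parents}}\La^{\lambda(i)}\alpha_i^2+\delta^2\sum_{\text{children}}\La^{\lambda(i)}\frac{\alpha_i^2}{q_i},\label{E:tree1}\\
\sum_{\text{children}}q_i(My)_i^2\lesssim\delta^2|y|^2.\label{E:tree2}
\end{gather}

Now let $y\in Y'$ with $\|y\|=1$. Write $y=\sum y_j$ with $y_j\in\Sigma_{j-6}$ and $\sum\La^j|y_j|^2\lesssim1$. By \eqref{E:local} we can choose $\mathcal K_j$ as above and split the restriction of $My_j$ to the cells into three disjoint parts $x_j+x_j'+x_j''$. Here $x_j$ is the restriction to $\mathcal K_j$, $x_j'$ is the restriction to the epochs at most $j+2$, and $|x_j''|\le\vp_j$.

We have $AS\sum x_j'=\tilde AS\tilde M(\La^{j/2}y_j)_j$, which has norm $O(\delta)$ by \eqref{E:hilb}. Also $Sx_j''$ is $j$-local and $|Sx_j''|\lesssim\vp_j/\vp_{j-1}$. So $\|AS\sum x_j''\|\lesssim\delta$ by Lemma \ref{L:est}(a).

For $x=\sum x_j$ and a cell $\beta$, let $p_\beta$ be the modulus of $x$ at the parent, and let $c_\beta$ be the sum of its moduli at the children. The Cauchy--Schwarz inequality and \eqref{E:tree2}, applied to each $y_j$, give
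\[
\sum\La^{\lambda(\beta)}p_\beta^2\lesssim1,\qquad\sum\La^{\lambda(\beta)}c_\beta^2\lesssim\delta^2 .
\]
The entry of $Sx$ is $O(\delta p_\beta+c_\beta)$ at the parent and $O(p_\beta+c_\beta)$ at each child. Thus $\|ASx\|\lesssim\delta$ by \eqref{E:tree1}, and we have shown that $\|ASM\|\lesssim\delta$.

Finally, decompose $v\in X(n)$ as $\sum v_j$ in the same way. Let $\mathcal K_j$ consist of the cells of epoch at least $j+3$ whose rows meet the support of $v_j$. The parts of the $v_j$ in the lower epochs are controlled by $|\tilde AH^*|\lesssim1$. The other parts are controlled by \eqref{E:tree1}, because the columns of $H$ have norm $O(1)$. Hence $AH^*$ is regular.
\end{proof}

\section{Upper and lower estimates}\label{S:5}

We return to the subspace $E$ and the profile $\nu$ of Section \ref{S:3}. For the upper estimate we first treat a direct sum of ranges of local projections.

\begin{lem}\label{L:proj}
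Let $\Pi_k$ be a $k$-local orthogonal projection on $\R^{m_k}$, and let $K\subset X(m)$ be the range of $\bigoplus\Pi_k$. Then $K\oplus X(g)\simeq X(h)$, where $g,h\preceq C(\rk\Pi_k+\vp_km_k)_k$ and $C$ is absolute.
\end{lem}

\begin{proof}
Put $\Pi_{k,0}=\Pi_k$. Given $\Pi_{k,j}$, choose $J$ for its range by Theorem \ref{T:select}(c) with $\eta=\vp_{k+j}$. The polar part $v$ of $P_J\Pi_{k,j}$ is $(k+j)$-local and maps this range isometrically into $\R^J$. Let $\Pi_{k,j+1}=1-vv^*$ on $\R^J$. Its rank is at most $\vp_{k+j}m_k+1$.

Form the sum of the ranges of all the $\Pi_{k,j}$, placing $\Pi_{k,j}$ at level $k+j$. Pairing the values of $j$ as $(0,1),(2,3),\dots$ identifies this sum with a space $X(h)$. Pairing them as $(1,2),(3,4),\dots$ identifies it with $K\oplus X(g)$. These maps and their inverses are triangular. The bounds on $g$ and $h$ follow from $\sum_j\La^j\vp_{k+j}\le2\vp_k$.
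\end{proof}

\begin{thm}\label{T:upper}
There are small profiles $g$ and $h$ such that $E\oplus X(g)\simeq X(h)$.
\end{thm}

\begin{proof}
Call an operator \emph{thin} if, for any prescribed absolute constant $\delta>0$, it is within $\delta$ of an operator which factors regularly through a graded space of small profile. Thinness is preserved by sums and by composition with regular operators of norm $O(1)$. We shall use only one value of $\delta$ in the end.

Let $s,s'\in\{0,1\}$. Suppose that $c_k$ is a $(k+1)$-local matrix on $I_k\cup I_{k+1}$, that $|c_k|\lesssim1$, and that $(|c_k|_{\HS}^2)$ is small. Then
\begin{equation}\label{E:band}
\textstyle\sum_k\iota_{k+s}c_k\iota_{k+s'}^*\quad\text{is thin.}
\end{equation}
Indeed, $c_k$ is within $\delta$ of $c_k\cdot\min(1,c_k^*c_k/\delta^2)$. Proposition \ref{P:sample} applies to the direct sums of these two factors, and the resulting profile is small by Lemma \ref{L:est}(a) and \eqref{E:card}.

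\smallskip\noindent\emph{Step 1: a thin perturbation of $V$.}
Define $U:G\to Z$ by $U\iota_k=\iota_ka_k-\iota_{k-1}b_k$. The nonzero blocks of $1-U^*U$ and $1-UU^*$ are, up to signs and adjoints, $2a_kb_k$, $a_kb_{k+1}$, $a_kb_k$ and $1-a_k^2-b_{k+1}^2$. So both operators are thin, by Lemma \ref{L:small} and \eqref{E:band}.

Put $R=V-U$. Then $R\iota_k=\iota_{k-1}b_k-\Phi_{k-1}^*d_k$, so Theorem \ref{T:frame}(b) applies and $A=RR^*=RV^*-RU^*$ has norm $O(1)$. Moreover,
\[
R^*\iota_{k-1}=\iota_k(b_k-d_kd_{k-1})-\sum_{j\ge k}\iota_{j+1}d_{j+1}u_{kj},
\]
and this vanishes outside $I_{k-1}\cup I_k$. We have $b_k-d_kd_{k-1}=d_k(d_k-d_{k-1})-a_kb_k$. Computing in eigenbases of $d_k$ and $d_{k-1}$ gives
\[
|d_k(d_k-d_{k-1})|_{\HS}\le|d_k^2-d_{k-1}^2|_{\HS}\le2|a_k-a_{k-1}|_{\HS}.
\]
By Lemma \ref{L:small}, $(|R^*\iota_k|_{\HS}^2)_k$ is small. Since $|R\iota_{j+1}d_{j+1}z|\lesssim|b_{j+1}z|$, Lemmas \ref{L:est}(a) and \ref{L:small} show that $(\La^{-k}\sum_i\|A\iota_ke_i\|^2)_k$ is small as well.

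The operator $M=(1-VU^*)V=(1-UU^*-RU^*)V$ is triangular. Its rows at level $k$ vanish outside $I_k\cup I_{k+1}$, and $(|M^*\iota_k|^2_{\HS})_k$ is small. By Proposition \ref{P:sample}, with $W_k=I_k\cup I_{k+1}$, the operator $AM$ is thin.

Let $\Gamma=1-U^*V=R^*V$. Then $M=V\Gamma$ and $AM=R\Gamma^2$. Hence $\Gamma^3=(1-U^*U)\Gamma^2-U^*AM$ is thin. Put $V'=V\exp(\Gamma+\Gamma^2/2)$. The entire function $(1-z)\exp(z+z^2/2)-1$ is divisible by $z^3$, so $U^*V'-1$ is thin. Therefore
\[
V'-U=(1-UU^*)V'+U(U^*V'-1)\quad\text{is thin.}
\]

\smallskip\noindent\emph{Step 2: completing $U$ to an isomorphism.}
Apply the first part of Theorem \ref{T:select}(c), with $\eta=\vp_{k+1}$, to the spectral subspace $\{a_k\ge2/3\}$ of $\R^{I_k}$. Fix a continuous $\chi:[0,1]\to[0,1]$ equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,1]$. Then $\chi(a_k)$ is bounded below on $\R^\sigma$, so the orthogonal projection $p_k$ onto $\chi(a_k)\R^\sigma$ is $k$-local. It lies below the spectral projection $\{a_k>1/3\}$. Comparing ranks,
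\[
|p_k-a_k|_{\HS}^2\lesssim|a_kb_k|_{\HS}^2+\vp_{k+1}\#I_k+1 .
\]
This profile is small, and hence so is $(|p_k-p_{k+1}|_{\HS}^2)_k$.

Let $q_k=1-p_k$. The spectral subspace $\{q_kp_{k+1}q_k\ge1/2\}$ of $\R^{I_k\cup I_{k+1}}$ has dimension at most $2|p_k-p_{k+1}|^2_{\HS}$. Choose $J_k$ for it by Theorem \ref{T:select}(c) with $\eta=\vp_{k+2}$. Then $(\#J_k)$ is small. Define
\[
T_k:q_{k+1}\ell_2(I)\oplus\R^{J_k}\to q_k\ell_2(I),\qquad T_k(x,z)=q_k(x+z).
\]
On $q_k\ell_2(I)$ the operator $T_kT_k^*=q_k(q_{k+1}+P_{J_k})q_k$ is bounded below in terms of $\vp_{k+2}$. Thus $(T_kT_k^*)^{-1/2}T_k$ is a $(k+1)$-local coisometry. Its kernel $K_k$ has dimension $\#J_k+\rk p_k-\rk p_{k+1}$, which is a small profile. Its first component $t_k$ satisfies $|t_k-q_kq_{k+1}|_{\HS}^2\le|q_k-T_kT_k^*|_{\HS}^2$, which is also small.

Define $U':G\to Z$ by $\iota_k^*U'=p_k\iota_k^*-t_kq_{k+1}\iota_{k+1}^*$. By \eqref{E:band}, $U'-U$ is thin. Combining the identity maps on the ranges of the $p_k$, the coisometries, and the projections onto the $K_k$, we obtain an isomorphism
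\[
G\oplus X((\#J_k)_k)\simeq Z\oplus\textstyle\bigoplus K_k
\]
with corner $U'$. It is unitary for $|\cdot|$, and both it and its inverse are triangular. Apply Lemma \ref{L:proj}, placing $K_k$ at level $k+2$. We obtain graded spaces $F_1,F_2$ of small profile and a regular isomorphism $\hat U:G\oplus F_1\to Z\oplus F_2$ with corner $U'$.

\smallskip\noindent\emph{Step 3: cancelling $G$.}
The operator $V'$ has a left inverse of norm $O(1)$ whose kernel is $\ker V^-\simeq E$. Since $V'-U'$ is thin, there is $V''$ so close to $V'$ that it is regularly left invertible and its range also has complement $\ker V^-$, while $V''-U'$ factors through a graded space of small profile. Then
\[
\hat U^{-1}\binom{V''}{0}=\iota+B_1B_2 ,
\]
where $\iota:G\to G\oplus F_1$ is the inclusion, $B_2:G\to F$ and $B_1:F\to G\oplus F_1$ are regular, and $F$ has small profile. This operator is left invertible with cokernel $E\oplus F_2$. By row and column operations, the same holds for
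\[
\begin{pmatrix}\iota&B_1\\-B_2&1\end{pmatrix}:G\oplus F\to(G\oplus F_1)\oplus F .
\]
The entry of this matrix from $G$ to $G$ is the identity. Eliminating with that entry leaves a regularly left invertible map $F\to F_1\oplus F$ with cokernel $E\oplus F_2$. Hence $E\oplus F_2\oplus F\simeq F_1\oplus F$.
\end{proof}

We now prove the matching lower estimate.

\begin{thm}\label{T:lower}
There are a subspace $E'\subset E$ and a profile $n$ with finite values such that $E\simeq X(n)\oplus E'$ and $\nu\preceq Cn$, where $C$ is absolute.
\end{thm}

\begin{proof}
We choose a large absolute integer $\rho$ and then a small absolute $\kappa>0$. Put $\delta=\La^{-\rho/4}$ and $k'=k+\rho+1$. In this proof the constants in $\lesssim$ and $O(\cdot)$ do not depend on $\rho$ or $\kappa$.

Let $W_k$ have as columns the vectors $\sqrt{\ba_k}\,\omega e_i$ of \eqref{E:nu}, one for each $i$, $\omega$ and value of $\mathbf r$, multiplied by the square root of the probability of that value. Then $W_k$ is $k$-local and $|W_k|^2_{\HS}=\nu_k$. By \eqref{E:card} it has at most $\vp_{k+1}^{-1/2}\nu_k$ columns. By \eqref{E:R1} and \eqref{E:card}, $\tr(W_k^*b_{k+1}W_k)\le3\nu_k/\La$. Thus \eqref{E:orbit} gives
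\[
|\xi_{k,j}W_k|_{\HS}^2-|\xi_{k,j+1}W_k|_{\HS}^2=|d_{j+1}\xi_{k,j}W_k|_{\HS}^2\le8\La^{k-j-1}\nu_k\qquad(j\ge k).
\]
Let $W_k'$ be $N_{k'}$-sparse and within $\vp_{k'}$ of $\xi_{k,k+\rho}W_k$, and put $Y_k=\Phi_{k+\rho}^*W_k'$. Then
\begin{equation}\label{E:Y}
|Y_k|_{\HS}^2\ge\nu_k/2,\qquad|V^*Y_k|_{\HS}^2\lesssim\delta^4\nu_k .
\end{equation}

For $y\in Z$ let $\eta_j^2=\E|\bb_j\Phi_{j-1}y|^2+|\iota_j^*y|^2$. Then $|\Phi_jy-\Phi_{j-1}y|\le2\eta_j$. Also
\[
|W_k^*z|^2\lesssim|b_{k-2}z|^2+|b_{k-1}z|^2+\E|\bb_kz|^2+\La^{-2k}|z|^2,\qquad|\xi_{k,j}^*z-z|\le\sum_{k<i\le j}|b_iz| .
\]
Together these give $|Y_k^*y|\le C_\rho(\sum_{j=k-2}^{k+\rho}\eta_j+\La^{-k}|y|)$. We have $\sum\eta_j^2\lesssim|y|^2$, because $d_j\Phi_{j-1}=a_j\iota_j^*-\iota_j^*V^*$. With Theorem \ref{T:frame}(a), we conclude that
\begin{equation}\label{E:Y2}
\sum_k|Y_k^*y|^2\le C_\rho|y|^2,\qquad\sum_k\La^{k'}|Y_k^*y|^2\le C_\rho\|y\|^2 .
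\end{equation}

We next combine the columns $Y_\alpha$ of $Y_k$ into unit vectors. By \eqref{E:Y}, the columns with $|Y_\alpha|^2\ge\vp_{k+1}$ and $|V^*Y_\alpha|^2\lesssim\delta^4|Y_\alpha|^2$ have squared norms summing to at least $\nu_k/4$. Divide them into classes $\pi\le|Y_\alpha|^2<2\pi$, with $\pi$ dyadic. Let $d=N_{k'}^2$ and $q=\lceil d/(\kappa\pi)\rceil$. Arrange each class into copies of the grid $\{1,\dots,q\}^d$. At most $N_{k'+1}$ columns are left over, so the number of axis-parallel lines in these grids is at least a constant times $\kappa(\nu_k-O(N_{k'+1}))$.

For each line $\ell$, independently, let $h_\ell$ be a random vector of signs on $\ell$. By the Paley--Zygmund and Markov inequalities, with probability bounded below,
\[
|Y_kh_\ell|^2\ge q\pi/2\qquad\text{and}\qquad|V^*Y_kh_\ell|^2\lesssim\delta^4q\pi .
\]
Condition on this event and put $y_\ell=Y_kh_\ell/|Y_kh_\ell|$. Each column lies on $d$ lines. So \eqref{E:Y2} shows that $v_\ell=y_\ell\oplus\delta^{-1}V^*y_\ell$ satisfies $\sum\E\,v_\ell\otimes v_\ell\le C_\rho\kappa$, where the sum is over all lines for all $k$. Also $|v_\ell|^2\le1+O(\delta^2)$. By Theorem \ref{T:select}(a), for small $\kappa$ we can fix the signs so that $(y_\ell)$ has Bessel bound at most $c=1+O(\delta)$ and $(V^*y_\ell)$ has Bessel bound $O(\delta^2)$.

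Subtracting the Gram matrix of $(y_\ell)$ from $c$ times the identity gives a positive matrix with diagonal $O(\delta)$ and norm $O(1)$. Regard it as a Gram matrix. Group the lines belonging to each $k$ into sets of size $\lceil1/\delta\rceil$, and apply Theorem \ref{T:select}(a) to a uniform choice from each set. Give the chosen lines level $k'$, and let $n$ be the resulting profile. Then $\nu\preceq Cn$. The map $T:X(n)\to Z$, $Te_\ell=y_\ell$, satisfies
\[
|T^*T-1|\lesssim\delta,\qquad|T^*V|\lesssim\delta .
\]
Both $T$ and $T^*V$ are triangular, the latter because $\Phi_jVQ_j=0$. Hence $\|T\|\lesssim1$ and $\|T^*V\|\lesssim\delta$.

Two points of a grid lie on at most one line. So for $d$-sparse $z$,
\[
\sum_\ell\frac{\ip{z}{h_\ell}^2}{|Y_kh_\ell|^2}\le\frac{2\kappa}{d}\Big(d|z|^2+\Big(\sum|z_\alpha|\Big)^2\Big)\le4\kappa|z|^2 .
\]
The map $P_{k'}T^*$ is $\Phi_{k'-1}$ followed by an operator of norm at most $|T|$. If $y'$ is $(k'-1)$-local, then $\Phi_{k'-1}y'$ is within $\vp_{k'}$ of an $N_{k'}$-sparse vector, which $W_k'^*$ maps to a $d$-sparse vector. Therefore
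\[
|P_{k'}T^*y'|\le2\sqrt\kappa\,|Y_k^*y'|+O(\vp_{k'}).
\]
Apply this to best approximations $y'\in\Sigma_{k'-1}$ of a unit vector $y\in Z$. By \eqref{E:Y2} and Lemma \ref{L:est}(b), $T^*$ is regular. Next apply it to $y'=Tv'$, where $v'\in\Sigma_{k'-1}$ is a best approximation of a unit vector $v\in X(n)$. This gives
\[
|P_{k'}(T^*T-1)v|\lesssim(\delta+\sqrt\kappa)\sigma_{k'-1}(v)+\sqrt\kappa\,|Y_k^*Tv|+\vp_{k'},
\]
and so $\|T^*T-1\|\lesssim\delta+C_\rho\sqrt\kappa$.

For suitable $\rho$ and $\kappa$, the operator $T^*(1-VV^-)T=T^*T-(T^*V)V^-T$ is thus within $1/2$ of the identity. Hence the identity of $X(n)$ factors regularly through $\ker V^-\simeq E$.
\end{proof}

The upper and lower estimates differ by a constant factor. Repeating the lower estimate removes this difficulty.

\begin{thm}\label{T:graded}
Every infinite dimensional subspace $E$ of a graded space with finite levels is isomorphic to a graded space with finite levels.
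\end{thm}

\begin{proof}
Let $E^0=E$. Applying Theorems \ref{T:upper} and \ref{T:lower} repeatedly, we obtain subspaces $E^i$ and profiles with
\[
E^i\simeq X(n^i)\oplus E^{i+1},\qquad E^i\oplus X(g^i)\simeq X(h^i),\qquad g^i,h^i\preceq C_0n^i .
\]
Here $C_0$ is absolute, and so does not depend on $i$. Fix $r\ge14C_0^2$. For $i<r$, the identity of $X(n^r)$ factors regularly through $X(h^i)$. By Proposition \ref{P:trace},
\[
g^r\preceq C_0n^r\preceq7C_0h^i\preceq7C_0^2n^i .
\]
Averaging over $i<r$ gives $g^r\preceq n/2$, where $n=\sum_{i<r}n^i$. Since $E$ contains a complemented copy of $\ell_2$, Proposition \ref{P:absorb} yields
\[
E\cong E^r\oplus X(n)\oplus\ell_2\cong E^r\oplus X(g^r)\oplus X(n')\oplus\ell_2\cong X(h^r+n')\oplus\ell_2 .
\]
Finally, $\ell_2\cong X(1,1,\dots)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:class}]
Let $E\subset X$ be infinite dimensional. Suppose first that the inclusion of $E$ into $\ell_2$ is compact. Divide $\N$ into successive finite levels so that $|(1-Q_k)x|\le\La^{-k}\|x\|$ on $E$. The corresponding graded norm is equivalent on $E$ to the norm of $X$, and Theorem \ref{T:graded} applies.

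Now suppose that the inclusion is not compact. Then $E$ contains a small perturbation of a bounded block sequence $(u_i)$ with $|u_i|=1$. By \eqref{E:disjoint}, this sequence is dominated by the basis of $X$. Since $\sup_i\sigma_k(u_i)\le1/2$ for some $k$, each $u_i$ has a coordinate bounded away from zero. Using these coordinates as biorthogonal functionals, we see that $E$ contains a complemented copy of $X$. As $X\cong X\oplus X$, we get $E\cong E\oplus X$. It remains to show that $E\oplus X\cong X$.

Carry out the construction of Section \ref{S:3} with all coordinates at level $0$. The matrices $\ba_k^p$ need no longer converge, so we take their ultraproducts as in Lemma \ref{L:step}. Being $k$-local uniformly in $p$, they define $k$-local matrices $\ba_k$ on $\mathcal H_0$. Some countable set $I\supset\N$ of basis vectors of $\mathcal H_0$ spans a subspace invariant under all of them. Inequality \eqref{E:Ric} and Lemma \ref{L:E}(b) pass to this limit. The proof of Lemma \ref{L:E}(a) shows that the restriction to $\N$ of $\lim_j\xi_{k,j}w$ lies in $E$. The proof of Theorem \ref{T:frame} then shows that $\Phi$ is a regular isomorphism of $\ker V^-$ onto a space containing $E$, which restriction to $\N$ projects onto $E$. Hence $Z\simeq E\oplus F$ for some subspace $F$ of $Z$.

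Let $Z_k,E_k,F_k$ denote these spaces with the norms $(\|x\|^2+\La^k|x|^2)^{1/2}$. Uniformly in $k$, we have $Z_k\cong E_k\oplus F_k$ and $F_k\cong F_{k+1}$. Therefore
\[
E\oplus\Big(\sum_{k\ge1}Z_k\Big)_{\ell_2}\cong\Big(\sum_{k\ge0}E_k\oplus F_{k+1}\Big)_{\ell_2}\cong\Big(\sum_{k\ge0}Z_k\Big)_{\ell_2}.
\]
The space $Z_k$ is uniformly equivalent to $Z$ with all levels below $k$ raised to $k$. By \eqref{E:disjoint}, both sums of the $Z_k$ are isomorphic to $X(\infty,\infty,\dots)=Z$. Thus $E\oplus Z\cong Z$. By Lemma \ref{L:embed}, $Z$ is complemented in $X$, and hence $E\oplus X\cong X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The space $X$ is reflexive and its unit vectors form a symmetric basis. We have $\|e_1+\dots+e_m\|^2/m\to\infty$, whereas a normalized unconditional basis of $\ell_2$ is equivalent to an orthonormal one. So $X$ is not isomorphic to $\ell_2$. By Theorem \ref{T:class}, every subspace of $X$ has an unconditional basis.
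\end{proof}

\end{document}
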